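\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{definition}
\newtheorem{claim}[thm]{Claim}
\numberwithin{equation}{section}

\newcommand{\F}{{\mathbb F}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\sO}{{\mathcal O}}
\newcommand{\sB}{{\mathcal B}}
\newcommand{\sK}{{\mathcal K}}
\newcommand{\sP}{{\mathcal P}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\Fr}{\operatorname{Fr}}
\renewcommand{\tilde}{\widetilde}

\begin{document}

\title[Open homomorphisms]{Open homomorphisms between tame fundamental groups of affine curves over $\overline{\F}_p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

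\begin{abstract}
Consider two affine hyperbolic curves over $\overline{\F}_p$ with the same genus and the same number of cusps. We prove that every open homomorphism between their tame fundamental groups, or between the maximal prosolvable quotients of these groups, comes from an isomorphism of schemes. This settles the weak Hom-version conjecture of Hu, Yang and Zong at every closed point of $M_{g,n}$, for all $p$, all $g$ and all $n\ge 1$. In particular, if the two curves are not isomorphic as schemes, then each has a solvable tame Galois group which the other does not have.
\end{abstract}

\maketitle

\section{Introduction}

This article is about the extent to which the tame covers of a curve in characteristic $p>0$ locate it in the moduli space.

Let $U$ be a smooth connected curve over an algebraically closed field. It has type $(g,n)$ if its smooth compactification has genus $g$ and has $n$ points outside $U$, called the cusps. It is hyperbolic if $2g-2+n>0$. In characteristic $0$ the fundamental group of $U$ depends only on the type. In characteristic $p$ the tame fundamental group $\pi_1^t(U)$ is still finitely generated, but it varies with $U$.

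Let $M_{g,n}$ be the coarse moduli space over $\F_p$ of hyperbolic curves of type $(g,n)$, with unordered cusps. Its closed points correspond to the curves over $k=\overline{\F}_p$, taken up to isomorphism of schemes. To any point $x\in M_{g,n}$ is attached the group $\pi_1^t(x)$ of a geometric curve above $x$. If $x_2$ lies in the closure of $x_1$, specialization gives a surjection $\pi_1^t(x_1)\to\pi_1^t(x_2)$, see \cite[Expos\'e~XIII]{SGA1}. The \emph{weak Hom-version conjecture} of Hu, Yang and Zong \cite{HYZ24} is the converse: an open homomorphism $\pi_1^t(x_1)\to\pi_1^t(x_2)$ should exist only if $x_2$ lies in the closure of $x_1$. It strengthens Tamagawa's conjecture \cite[Conjecture~2.2]{Tam02} that $\pi_1^t(x)$ determines $x$. All homomorphisms of profinite groups are understood to be continuous.

Our main result is the following.

\begin{thm}\label{thm:main}
Let $U_1,U_2$ be affine hyperbolic curves of the same type over $k=\overline{\F}_p$. Let $\Pi_1,\Pi_2$ be their tame fundamental groups, or else the maximal prosolvable quotients of these. Then every open homomorphism $\Pi_1\to\Pi_2$ is an isomorphism. Up to an inner automorphism, it is induced by a unique isomorphism of schemes $U_1\to U_2$.
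\end{thm}

\begin{cor}\label{cor:hom}
Let $n\ge1$, and let $x_1,x_2\in M_{g,n}$ with $x_1$ closed. There is an open homomorphism $\pi_1^t(x_1)\to\pi_1^t(x_2)$ if and only if $x_2=x_1$.
\end{cor}

\begin{cor}\label{cor:finite}
Let $U_1,U_2$ be as in Theorem~\ref{thm:main}, and not isomorphic as schemes. Then some finite solvable group is the Galois group of a connected tame cover of $U_2$, but of no connected tame cover of $U_1$.
\end{cor}

Thus no affine curve over $k$, however general, has all the tame Galois groups of a different curve of its type.

Corollary~\ref{cor:hom} is proved for $g=0$ in \cite{HYZ24}. Yang \cite{Yan20} extends this to stable curves of genus $0$, and announces the type $(1,1)$. For isomorphisms of fundamental groups of curves over $k$, genus $0$ is due to Tamagawa \cite{Tam99, Tam03}, and once-punctured elliptic curves were treated by Sarashina \cite{Sar20}. In higher genus, by Raynaud \cite{Ray02}, Pop--Sa\"idi \cite{PS03} and Tamagawa \cite{Tam04}, a given group belongs to only finitely many closed points. We know of no case of Corollary~\ref{cor:hom} with $g\ge2$ in the literature. We do not treat projective curves or non-closed points $x_1$, see Section~\ref{sec:rmk}.

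\medskip

Let us describe the proof. The tame character identifies the inertia group of a cusp with $\varprojlim_m\mu_m(k)$. An isomorphism between two inertia groups is therefore the same thing as an automorphism of the group $k^\times$. We rely on the following result, proved in \cite{HYZ24} for tame fundamental groups and in \cite[Theorem~0.4]{Yan20} for both versions. For isomorphisms it goes back to \cite[Section~5]{Tam03}.

\begin{thm}[Hu--Yang--Zong, Yang]\label{thm:inertia}
In the situation of Theorem~\ref{thm:main}, let $\alpha\colon\Pi_1\to\Pi_2$ be surjective. Then the inertia groups of $\Pi_2$ are exactly the images of the inertia groups of $\Pi_1$, and the automorphisms of $k^\times$ so obtained are restrictions of field automorphisms of $k$.
\end{thm}

Beyond this we use one elementary fact: inflation along $\alpha$ is injective on $H^1$ with coefficients in a character $\Pi_2\to k^\times$. Artin--Schreier theory turns this $H^1$ into the stable part of a twisted Cartier operator on a space of differential forms. We only get an inequality between the two curves. An operator which degenerates on $U_1$ degenerates on $U_2$, but nothing is given in the other direction. We must therefore produce many degenerate operators, whatever $U_1$ is.

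To do so we compose them. After passing to a cover, the curve has many units, and the operators $C^f\circ u$, with $C$ the Cartier operator and $u$ a unit, form a monoid. We twist by a sufficiently general torsion line bundle. In Section~\ref{sec:group} we show that a finite group generated by such operators contains all the transvections $\eta\mapsto\eta+\Res_Q(\eta)v$ attached to a cusp $Q$. This uses a theorem of Larsen and Pink. With these transvections we can create or remove a kernel at will, and we can even build an operator equal to zero.

As in Uchida's theorem \cite{Uch77}, we then recover multiplication first and addition second. The zero operator shows that $\alpha$ respects the Kummer characters of units. If it did not, the corresponding operators on $U_2$ would be twisted by points dense in an abelian variety, and Sections~\ref{sec:cartier} and~\ref{sec:torsion} show that one of them would not be nilpotent. Next, $\alpha$ identifies the finite groups attached to the two curves. Transvections compose by adding vectors, so the units of the two curves satisfy the same linear relations over $\F_p$.

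\section{Characters and the Cartier operator}\label{sec:cartier}

In this section and in Section~\ref{sec:group}, $X$ is a smooth connected projective curve of genus $g\ge2$ over $k$, with function field $K$ and canonical bundle $\omega$. We fix a finite set $S$ of cusps, and $\Pi$ is the tame fundamental group of $U=X\setminus S$ or its maximal prosolvable quotient. A \emph{unit} is an element of $\sO(U)^\times$. We write $J=\operatorname{Pic}^0(X)$, and $J'$ for its group of points of order prime to $p$. The letter $q$ denotes a power $p^f$, with $f\geq 1$.

A \emph{character} is a homomorphism $\Pi\to k^\times$ with open kernel. For $u\in K^\times$ and $t\in\Z_{(p)}/\Z$, let $\chi(u,t)$ be the character by which the Galois group of $K$ acts on $u^t$. It factors through $\Pi$ when $t\dv(u)$ is integral on $U$, and all characters arise so. The \emph{exponent} $t\dv(u)\in(\Z_{(p)}/\Z)^S$ describes its restriction to the inertia groups.

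Let $N=\sO(E)$ be a line bundle and $D$ a divisor supported on $S$, with $D-(q-1)E=\dv(u)$. We put $\chi_{N,D}=\chi(u,1/(q-1))$. For $D=0$ this gives an isomorphism $L\mapsto\chi_L$ from $J'$ onto the group of unramified characters. We set
\[
\gamma(\chi)=\dim_kH^1(\Pi,k(\chi^{-1}))+
\begin{cases}1&\text{if $\chi\neq1$ is unramified,}\\0&\text{otherwise.}\end{cases}
\]
Applying Frobenius to the coefficients shows $\gamma(\chi^p)=\gamma(\chi)$.

Let $N$ have degree $1$, and let $D$ be effective of degree $q-1$. The rule $\eta\otimes s^q\mapsto C^f(\eta)\otimes s$ defines a $q^{-1}$-linear map
\[
T_D(N)\colon H^0(\omega\otimes N^q(-D))\to H^0(\omega\otimes N)
\]
between spaces of dimension $g$. If $D'$ is effective of degree $q'-1$, then
\begin{equation}\label{eq:comp}
T_{D+qD'}(N)=T_{D'}(N)\circ T_D(N^{q'}(-D')).
\end{equation}
The \emph{stable rank} of a semilinear endomorphism is the rank of its high powers. The next lemma is the usual Artin--Schreier computation, compare \cite{Tam03}, and \cite[Section~4]{ESS22} for coefficients of any rank.

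\begin{lem}\label{lem:hw}
If moreover $D$ is supported on $S$ and $N^q(-D)\cong N$, then the stable rank of $T_D(N)$ is $\gamma(\chi_{N,D})$.
\end{lem}

\begin{proof}
With $E,u$ as above, the operator is $C^f\circ u$ on $H^0(\omega(E))$. Let $\chi=\chi_{N,D}$, and let $Y$ be the smooth projective curve with function field $K(v)$, where $v^{q-1}=u$. Both $[K(v):K]$ and the inertia groups have order prime to $p$. So $H^1(\Pi,k(\chi^{-1}))$ is the $\chi$-eigenspace of $H^1(Y,\F_p)\otimes k$. By the Artin--Schreier sequence and Serre duality, its dimension is the stable rank of $C^f$ on the $\chi^{-1}$-eigenspace of $H^0(Y,\omega_Y)$.

This eigenspace consists of the regular forms $\eta/v$ with $\eta$ a rational form on $X$, and $C^f(\eta/v)=C^f(u\eta)/v$. At a point $y$ above $x$, with ramification index $e$, we have
\[
\ord_y(\eta/v)+1=e\big(\ord_x\eta+E_x+1-D_x/(q-1)\big).
\]
If no coefficient of $D$ equals $q-1$, then $\chi$ is ramified and the eigenspace is $H^0(\omega(E))$. Otherwise $D=(q-1)c$ for a cusp $c$, we have $\chi=\chi_{N(-c)}$, and the eigenspace is $H^0(\omega(E-c))$. Its codimension in $H^0(\omega(E))$ is $1$ if $\chi\ne1$ and $0$ if $\chi=1$. The operator is bijective on the quotient, since $\ord_c\eta=-E_c$ implies $\ord_cC^f(u\eta)=-E_c$.
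\end{proof}

We now let $N$ vary. Let $\Fr\colon X\to X^{(q)}$ be the relative Frobenius, so that $N^q=\Fr^*N^{(q)}$. Up to a semilinear bijection, $T_D(N)$ is the linear map induced by the trace $\Fr_*\omega\to\omega_{X^{(q)}}$. These linear maps are the fibres of a morphism between vector bundles of rank $g$ on $\operatorname{Pic}^1(X^{(q)})$. In particular the rank of $T_D(N)$ is lower semicontinuous in $N$.

\begin{prop}\label{prop:generic}
Let $D$ be effective of degree $q-1$.
\begin{itemize}
\item[(i)] Let $A\subset J$ be an abelian subvariety and $N_0\in\operatorname{Pic}^1(X)$. For general $N\in N_0+A$, the rank of $T_D(N)$ is at least $\dim A$. In particular $T_D(N)$ is bijective for general $N\in\operatorname{Pic}^1(X)$.
\item[(ii)] If $D'=D+\dv(u)$ is effective and $u\notin k$, then the rational function $N\mapsto\det\big(T_D(N)^{-1}\circ T_{D'}(N)\circ u\big)$ on $\operatorname{Pic}^1(X)$ is not constant.
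\end{itemize}
\end{prop}

The case $A=J$ of (i) is the existence of the theta divisors of Raynaud \cite{Ray82} and Tamagawa \cite{Tam03}. We follow Raynaud in restricting to the kernel of the Verschiebung.

\begin{proof}
Let $d=\dim A>0$, let $B$ be the dual of $A$, and let $a\colon X\to J^\vee\to B$ come from an Albanese map. As $J^\vee\to B$ is smooth, $a^*$ is injective on regular $1$-forms. So the sum map $W=X^d\to B$ is generically \'etale.

Let $\sK=\operatorname{Spec}R$ be the kernel of $\Fr^*\colon A^{(q)}\to A$, and let $\sP$ be the Poincar\'e bundle on $B^{(q)}\times\sK$. The bundle $\Fr^*\sP$ is trivial, so the trace gives an $R$-linear map
\[
\tau\colon H^0(X,\omega\otimes N_0^q)\otimes R\to
H^0\big(X^{(q)}\times\sK,\ \omega_{X^{(q)}}\otimes N_0^{(q)}\otimes a^{(q)*}\sP\big).
\]
We claim that $\tau^{\otimes d}(\eta\otimes1)\neq0$ for every nonzero $\eta\in H^0(X,\omega\otimes N_0^q)^{\otimes d}$.

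By the theorem of the square, $\tau^{\otimes d}$ is the analogous map for $W\to B$. Trivialize $N_0$ and $\sP$ generically. The two trivializations of $\Fr^*\sP$ then differ by a unit $t=\sum t_i\otimes r_i$ of $k(B)\otimes R$, where $(r_i)$ is a basis of $R$, and
\[
\tau^{\otimes d}(\eta\otimes1)=\sum\operatorname{Tr}(t_i\eta)\otimes r_i.
\]
The group scheme $\sK$ is Cartier dual to the kernel $\sK'$ of $\Fr\colon B\to B^{(q)}$, and translation by $\sK'$ multiplies $t$ by the duality pairing or its inverse \cite[\S15]{Mum70}. This pairing is a nondegenerate tensor in $\sO(\sK')\otimes R$. Hence the $t_i$ restrict to a basis of the functions on a general fibre of $\Fr$, so they form a basis of $k(B)$ over $k(B^{(q)})$. As $W\to B$ is generically \'etale, they also form a basis of $k(W)$ over $k(W^{(q)})$. The trace is nonzero and $k(W^{(q)})$-linear, so some $\operatorname{Tr}(t_i\eta)$ is nonzero. This proves the claim.

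Let $\eta\ne0$ be the alternating tensor built on $d$ independent elements of $H^0(\omega\otimes N_0^q(-D))$. If (i) fails, the minors of size $d$ of our morphism of vector bundles vanish on the variety $N_0^{(q)}+A^{(q)}$, hence on its closed subscheme $N_0^{(q)}+\sK$. Then $\tau^{\otimes d}(\eta\otimes 1)=0$, a contradiction.

For (ii) take $A=J$. If the function is a constant $\lambda$, then in the same way $\tau^{\otimes g}$ kills $(u(x_1)\cdots u(x_g)-\lambda)\eta$. So $u(x_1)\cdots u(x_g)=\lambda$ on $X^g$, and $u$ is constant.
\end{proof}

\section{Torsion points whose orbit avoids a subvariety}\label{sec:torsion}

Let $A$ be an abelian variety over $k$, and $Z\subsetneq A$ a closed subset. The \emph{orbit} of a point $x$ of order prime to $p$ is the finite set of the $p^ix$. The first lemma is a form of a theorem of Boxall \cite{Box92}, whose argument we recall.

\begin{lem}\label{lem:boxall}
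Let $m$ be prime to $p$, and let $H\subset A[m^\infty]$ be a Zariski dense divisible subgroup. The points of $H$ whose orbit meets $Z$ lie in a finite union of proper subgroups of $H$. No such union is equal to $H$.
\end{lem}

\begin{proof}
Proper subgroups of a divisible group have infinite index, so the last assertion is Neumann's lemma \cite{Neu54}. For the first, it suffices to cover $Z\cap A[m^\infty]$ by finitely many proper closed subgroups of $A$. We may assume that $Z$ is irreducible and that $Z\cap A[m^\infty]$ is dense in it. After dividing by the reduced stabilizer of $Z$, no nonzero translation preserves $Z$, and it is enough to show that $Z$ is a point.

Let $\pi$ be the Frobenius of a finite field over which $A$, $Z$ and the points of $A[m^2]$ are defined. By the binomial formula, $\pi^j-1$ and $j(\pi-1)$ differ by an automorphism of $A[m^\infty]$. Let $x\in Z\cap A[m^\infty]$ be such that $(\pi-1)x$ has order $e>1$, and let $\ell$ be a prime factor of $e$. Then $\pi^{e/\ell}x-x$ has order $\ell$. So $x\in Z\cap(Z-t)$ for some nonzero $t\in A[m]$. If $\dim Z>0$, such points $x$ are dense in $Z$, and one of these $t$ preserves $Z$. This is a contradiction.
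\end{proof}

The points we shall need have prescribed digits, and we have no control on the primes dividing their order. For a word $\varepsilon=(\varepsilon_0,\dots,\varepsilon_{l-1})\in\{0,1\}^l$, put
\[
t_\varepsilon=\frac{\varepsilon_0+\varepsilon_1q+\dots+\varepsilon_{l-1}q^{l-1}}{q^l-1}\in\Z_{(p)}/\Z .
\]
Multiplication by $q$ permutes the digits cyclically.

\begin{prop}\label{prop:digits}
Let $\varphi\colon\Z_{(p)}/\Z\to A(k)$ be a homomorphism with Zariski dense image. There is a word $\varepsilon$ such that $q^j\varphi(t_\varepsilon)\notin Z$ for all $j\ge 0$.
\end{prop}

\begin{proof}
Let $l$ run through the factorials, and put $x_l=\varphi(1/(q^l-1))$. The groups $\langle x_l\rangle$ increase and exhaust the image of $\varphi$. For an abelian subvariety $B$, let $n_l(B)$ be the order of $x_l$ in $A/B$. Choose $B$ of least dimension such that, for some $c$, we have $n_l(B)\le l^c$ for infinitely many $l$. (The choice $B=A$ has this property.) We keep only those $l$. By minimality,
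\begin{equation}\label{eq:large}
\log n_l(B')/\log l\to\infty\quad\text{for every abelian subvariety }B'\subsetneq B.
\end{equation}

The cosets of $B$ contained in $Z$ form a proper closed subset of $A/B$. The closures of the groups $\varphi(\Z[1/m]/\Z)$ are abelian subvarieties, so one of these groups is dense. By Lemma~\ref{lem:boxall} applied to $A/B$, there is a point $a$ in the image of $\varphi$ such that none of the finitely many cosets $q^ja+B$ is contained in $Z$.

Let $\varepsilon$ be uniformly distributed in $\{0,1\}^l$, and put $s=\sum\varepsilon_iq^i$, so that $\varphi(t_\varepsilon)=sx_l$.

\begin{claim}
For large $l$, the probability that $sx_l\in a+B$ is at least $1/(2l^c)$.
\end{claim}

Let $n=n_l(B)$. We may assume $n>1$. For large $l$ the event is a congruence on $s$ modulo $n$. Let $\xi\not\equiv0\bmod n$, and write $\|\cdot\|$ for the distance to $\Z$. We always have $\|\xi q^i/n\|\ge1/n$, and $\|qy\|=q\|y\|$ if $\|y\|<1/(2q)$. So among any $\lceil\log_2n\rceil$ consecutive values of $i$, one satisfies $\|\xi q^i/n\|\ge1/(2q)$. The mean of $e^{2\pi\sqrt{-1}\,\xi s/n}$ therefore has absolute value
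\[
\prod_{i<l}|\cos(\pi\xi q^i/n)|\le\cos(\pi/2q)^{\lfloor l/\lceil\log_2n\rceil\rfloor}=o(l^{-c}).
\]
Fourier inversion on $\Z/n$ gives the claim.

Suppose that the proposition is false. For each $\varepsilon$ there is then a $j<l$ with $q^jsx_l\in Z$. Moreover $q^jsx_l$ has the same distribution as $sx_l$. Hence there is a coset $q^ja+B$, whose intersection with $Z$ we call $Z_1$, such that for infinitely many $l$
\[
\operatorname{Prob}(sx_l\in Z_1)\ge1/(2l^{c+1}).
\]
As $Z_1$ is not the whole coset, $d=\dim B$ is positive.

There are countably many $B'$ in \eqref{eq:large}. So we can choose integers $m_l=o(l)$ with $m_l/\log l\to\infty$, such that for each $B'\subsetneq B$ we have $q^{m_l}\le n_l(B')$ for large $l$. Cut the first $dm_l$ digits into $d$ blocks of length $m_l$. For a suitable choice of the other digits, the condition $sx_l\in Z_1$ defines a subset of $(\{0,1\}^{m_l})^d$ with $(2^{m_l})^{d-o(1)}$ elements.

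By a theorem of Erd\H{o}s \cite{Erd64}, for fixed $d,r$ and large $M$, a $d$-uniform hypergraph with $M$ vertices and at least $M^{d-r^{1-d}}$ edges contains a complete $d$-partite one with parts of size $r$. Our subset thus contains a product of $d$ sets whose sizes tend to infinity with $l$. Changing the digits of one block changes $s$ by a power of $p$ times a nonzero integer of absolute value less than $q^{m_l}$. For any given $B'\subsetneq B$ and large $l$, this changes $sx_l$ modulo $B'$.

Pass to an ultrapower $k^*$ of $k$. We obtain infinite sets $\Sigma_1,\dots,\Sigma_d\subset A(k^*)$ with $\Sigma_1+\dots+\Sigma_d\subset Z_1$. Each $\Sigma_i$ lies in a coset of $B$, and no two of its points are congruent modulo a proper abelian subvariety of $B$. (All abelian subvarieties of $B_{k^*}$ are defined over $k$.) Let $C_i$ be a component of positive dimension of the closure of $\Sigma_i$. Then $C_i-C_i$ generates $B$.

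Let $W$ be irreducible and closed in a coset of $B$. If $\dim(W+C_i)=\dim W$, then $C_i-C_i$ stabilizes $W$, so $W$ is the whole coset. By induction $C_1+\dots+C_d$ has dimension $d$. But it is contained in $Z_1$, a contradiction.
\end{proof}

\section{A finite group generated by Cartier operators}\label{sec:group}

This section concerns a single curve. Its goal is Proposition~\ref{prop:big}. Recall that every divisor of degree $0$ on $X$ has a principal multiple, because $k=\overline{\F}_p$.

\begin{defn}
We say that $(X,S)$ has enough units if $g\ge2$, $|S|\ge5$, and
\begin{itemize}
\item[1)] for any three cusps, the units having order $0$ at all three generate $K$ over $k$;
\item[2)] some $k$-automorphism of $X$ preserves $S$ and fixes no cusp.
\end{itemize}
\end{defn}

\begin{lem}\label{lem:rigid}
Let $(X_1,S_1)$ and $(X_2,S_2)$ have enough units.
\begin{itemize}
\item[(i)] A $k$-automorphism of $X_1$ which fixes all cusps, with at most two exceptions, is the identity.
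\item[(ii)] Let $j\colon S_1\to S_2$ be a bijection, and $\delta_i$ a $k$-automorphism of $(X_i,S_i)$, with $j\delta_1=\delta_2j$. Let $\iota\colon X_1\to X_2$ be an isomorphism of schemes which agrees with $j$ on $S_1\setminus\{Q\}$. Then $\iota\delta_1=\delta_2\iota$. If $\delta_1Q\ne Q$, then also $\iota(Q)=j(Q)$.
\end{itemize}
\end{lem}

\begin{proof}
For (i), take a fixed cusp $c$. A unit having order $0$ at $c$ and at the exceptions has an invariant divisor. So it is multiplied by a scalar, and evaluation at $c$ shows that the scalar is $1$. For (ii), apply (i) to $\delta_1^{-1}\iota^{-1}\delta_2\iota$. If $\delta_1Q\neq Q$, we get $\iota(Q)=\delta_2\iota(\delta_1^{-1}Q)=j(Q)$.
\end{proof}

Assume from now on that $(X,S)$ has enough units. We fix two distinct cusps $P,Q$. In the group of units taking the value $1$ at $Q$, we fix a subgroup $\Lambda$ of finite index with $k(\Lambda)=K$. Put
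\[
\Lambda_m=\{u\in\Lambda:\dv(u)\ge-mP\},\qquad\Lambda_\infty=\bigcup_m\Lambda_m,
\]
and let $W_m$ be the $k$-span of the finite set $\Lambda_m$. For each cusp $c\ne P,Q$, some element of $\Lambda_\infty$ has as divisor a positive multiple of $c-P$. It follows that the monoid $\Lambda_\infty$ generates the group $\Lambda$.

There are a function $\nu\ne0$ and an integer $m_0$ with
\begin{equation}\label{eq:cond}
\nu\cdot H^0(\sO(mP))\subset W_{m+m_0}\quad\text{for all }m\ge0.
\end{equation}
Indeed, let $x\in\Lambda_\infty$ have a pole of order $d>0$. For each class modulo $d$, choose $e_i\in\sO(X\setminus P)$ with least pole order in that class. Then $H^0(\sO(mP))$ lies in the span of the $x^je_i$ with $jd\le m$. It suffices to take for $\nu$ a common denominator of the $e_i$ in $k[\Lambda_\infty]$.

Let $K_0=\F_p(\Lambda)$, and let $\F_0$ be its finite field of constants. Then $K=K_0\otimes_{\F_0}k$, which gives a model of $X$ over $\F_0$. The group $\operatorname{Gal}(k/\F_0)$ fixes the elements of $\Lambda$, hence all cusps other than $Q$. By Lemma~\ref{lem:rigid}~(ii) it fixes $Q$ too. So we can fix a unit
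\[
y\in K_0,\qquad\dv(y)=h(Q-P),\quad h>0 .
\]

Let now $L\in J'$, and let $\F$ be its field of definition over $\F_0$. Write $L=\sO(E)$, with $E$ rational over $\F$ and disjoint from $Q$. We call $q=p^f$ \emph{adapted} to $L$ if $\F\subset\F_q$ and $L^{q-1}$ is trivial. For such $q$, let $w$ be the function with divisor $-(q-1)E$ and $w(Q)=1$, and put
\[
\kappa=C^f\circ w .
\]
This operator is $\F$-linear on $\F$-rational forms, and $u\circ\kappa=\kappa\circ u^q$. Put
\[
V=H^0(X_\F,\omega(E+P))\subset\tilde V=H^0(X_\F,\omega(E+P+Q)).
\]
These spaces have dimensions $g$ and $g+1$, and $V$ is the kernel of $\Res=\Res_Q\colon\tilde V\to\F$. We write $V_k=V\otimes_{\F}k$.

For $r\geq 1$ and a unit $u$, we call the operator $\kappa^ru$ \emph{admissible} if $\dv(u)\ge-(q^r-1)P$. Admissible operators are closed under composition and preserve $V_k$. By Lemma~\ref{lem:hw} with $N=L(P)$,
\begin{equation}\label{eq:sr}
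\text{the stable rank of }\kappa^ru\text{ on }V_k\text{ is }\gamma\big(\chi_L\cdot\chi(u,1/(q^r-1))\big).
\end{equation}

Put $L_j=L^{q/p^j}$ for $0\le j\le f$. These bundles lie in the orbit of $L$. The operator $\kappa$ is the isomorphism $w\colon L\to L_0$ followed by the maps $C\colon\omega\otimes L_j\to\omega\otimes L_{j+1}$. We call $L$ \emph{ordinary} if for $c=P,Q$ and all $L'$ in its orbit, the map
\[
T_{(p-1)c}(L'(c))\colon H^0(\omega\otimes L'^p(c))\to H^0(\omega\otimes L'(c))
\]
is bijective.

\begin{lem}\label{lem:span}
For each $b\ge0$ there is an integer $\mu(b)$, independent of $L$ and $q$, with the following property. Let $L$ be ordinary, $q\ge\mu(b)$, and $0\ne\eta\in H^0(X,\omega(E+bP+Q))$. Then the $k$-span of the forms $\kappa(u\eta)$, $u\in\Lambda_{\mu(b)}$, contains $V_k$.
\end{lem}

\begin{proof}
The divisor $\Delta=\dv(\nu\eta)+E+(m_0+b)P+Q$ is effective of degree $d=2g-1+m_0+b$. By \eqref{eq:cond},
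\[
H^0(\omega(E+p^eP-\Delta))=\nu\eta\cdot H^0\big(\sO((p^e-m_0-b)P-Q)\big)\subset W_{p^e}\,\eta .
\]
Fix $e_0$ with $p^{e_0}>d$, and let $\Phi$ be the $e_0$-th power of the absolute Frobenius. The map $C^{e_0}\colon\Phi_*(\omega(-\Delta))\to\omega$ is surjective, as it sends $t^{p^{e_0}-1}dt$ to $dt$ for a local parameter $t$. Its kernel contains $\sB(-\Delta)$ with torsion quotient, where $\sB$ is the kernel of $\Phi_*\omega\to\omega$. Choose $e\ge e_0$ such that $H^1(\sB\otimes N)=0$ for all line bundles $N$ of degree $p^{e-e_0}-d$. This choice depends only on $b$. Then
\[
C^{e_0}\colon H^0(\omega\otimes L_0(p^eP-\Delta))\to H^0(\omega\otimes L_{e_0}(p^{e-e_0}P))
\]
is surjective. The target contains $H^0(\omega\otimes L_{e_0}(P))$, which $C^{f-e_0}$ maps onto $V_k$ since $L$ is ordinary. We take $\mu(b)=p^e$.
\end{proof}

Let $q>m\ge h$. For $u\in\Lambda_m$, the operator $\kappa u$ induces an endomorphism $T_u$ of $\tilde V$ with $\Res\circ T_u=\Res$, because $w(Q)=u(Q)=1$. Comparing divisors also gives
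\[
\kappa y(\tilde V)\subset V,\qquad\kappa y^{-1}(V)\subset H^0(X_\F,\omega(E+Q))\subset\tilde V.
\]
A \emph{transvection} will mean a map $\tau_v\colon\eta\mapsto\eta+\Res(\eta)v$ of $\tilde V$, with $v\in V$. The transvections form a group isomorphic to $V$.

\begin{prop}\label{prop:big}
Fix $b_0\ge0$. For every sufficiently large $m$ there is a closed subset $Z\subsetneq J$ such that the following holds whenever the orbit of $L\in J'$ avoids $Z$, and $q>m$ is adapted to $L$.
\begin{itemize}
\item[(i)] The $T_u$, $u\in\Lambda_m$, are invertible, $\kappa y$ is injective on $V$, and $V'=\kappa y^{-1}(V)$ is a hyperplane of $\tilde V$ different from $V$.
\item[(ii)] The finite group $\tilde G$ generated by these $T_u$ acts irreducibly on $V$ and contains all transvections. These form its only minimal normal subgroup.
\item[(iii)] For $0\ne r\in W_{b_0}$ there is $u\in\Lambda_{m-b_0}$ such that $\kappa\circ ru$ is nonzero on $V$.
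\end{itemize}
\end{prop}

\begin{proof}
Choose $b\ge\max(b_0,3g+m_0)$ such that a generator of the field $\F_0$ is a quotient of two $\F_p$-linear combinations of elements of $\Lambda_b$. Let $m\ge\max(h,b+\mu(b+1))$, and let $p^e$ be the least power of $p$ exceeding $m$. We impose finitely many conditions on the orbit of $L$, each of which excludes a proper closed subset of $J$.

First we ask that $L$ be ordinary, as Proposition~\ref{prop:generic}~(i) allows. Then (iii) follows from Lemma~\ref{lem:span}. Next we exclude the curve of the bundles $\sO(x-P)$, $x\in X$. Then $L$ is nontrivial and $\omega(E+P)$ has no base point.

On $V_k$, the operator $\kappa u$ with $u\in\Lambda_m\cup\{y\}$ is the composite of bijections and of $T_D(L_e(P))$, where $D=\dv(u)+(p^e-1)P$. Likewise $\kappa y^{-1}\colon V_k\to H^0(\omega(E+Q))$ is the composite of bijections and of $T_D(L_e(Q))$, where $D=(h-1)P+(p^e-h)Q$. We ask that these finitely many maps $T_D$ be bijective. Then (i) holds, since $V\cap V'=H^0(X_\F,\omega(E))$ has dimension $g-1$.

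Let $G$ be the image of $\tilde G$ in $GL(V)$. By \cite[Theorem~0.2]{LP11} there is a constant $c(g)$ such that every finite subgroup of $GL_g(k)$ has normal subgroups $G_3\subset G_2\subset G_1$ of the following kind: $G_1$ has index at most $c(g)$, the quotient $G_1/G_2$ is a product of nonabelian simple groups, $G_2/G_3$ is abelian of order prime to $p$, and $G_3$ is a $p$-group. Fix a nonconstant $u\in\Lambda_m$. The determinant of $T_1^{-1}T_u$ on $V$ is the value at $L_e(P)$ of the nonconstant function of Proposition~\ref{prop:generic}~(ii). Our last condition is that this value have order greater than $c(g)$ in $k^\times$.

\begin{claim}
$G$ is absolutely irreducible on $V$, and $\tilde G$ contains a nontrivial transvection.
\end{claim}

On $\tilde V\otimes k$, the operator $\kappa u$ and the linear extension of $T_u$ differ by a Galois automorphism, which preserves $V_k$. So by Lemma~\ref{lem:span}, every nonzero $\tilde G$-stable subspace of $\tilde V\otimes k$ contains $V_k$. Thus $G$ is absolutely irreducible, and $G_3=1$. If $G_2=1$, then $G_1$ is perfect and $|\det G|\le c(g)$, which we have excluded. Hence $G_2$ is a nontrivial normal subgroup of order prime to $p$, and $V^{G_2}=0$.

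The kernel of $\tilde G\to G$ consists of transvections. If it were trivial, $G_2$ would act on $\tilde V$, trivially on $\tilde V/V$, and $\tilde V^{G_2}$ would be a $\tilde G$-stable line. We have just seen that there is none.

\begin{claim}
$V$ is irreducible as an $\F_p[G]$-module.
\end{claim}

The module $V$ is the sum of the $\F$-multiples of a simple submodule. So the image of $\F_p[G]$ in $\operatorname{End}(V)$ is a matrix algebra over a finite field $\F'$. Absolute irreducibility shows that $\F'\subset\F$ and that the representation $V$ descends to $\F'$. We must prove $\F'=\F$. Let $\sigma\in\operatorname{Gal}(\F/\F')$, and let $\theta$ be a $\sigma$-semilinear bijection of $V$ commuting with $G$. For $a_i\in\F$, $u_i\in\Lambda_b$ and $\eta_i\in V$ we have
\begin{equation}\label{eq:syz}
\sum a_iu_i\eta_i=0\quad\Longrightarrow\quad\sum\sigma(a_i)u_i\,\theta\eta_i=0 .
\end{equation}
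Indeed, for $u\in\Lambda_{m-b}$, the operator $\kappa u$ sends the second sum to $\theta(\sum a_iT_{uu_i}\eta_i)=0$, and Lemma~\ref{lem:span} applies.

Write a generator of $\F_0$ as $\lambda=r/r'$, as in the choice of $b$. Applying \eqref{eq:syz} to $(r-\lambda r')\eta=0$ gives $\sigma\lambda=\lambda$. So $\sigma$ acts on $K_0\otimes_{\F_0}\F$, fixing $K_0$.

Let $\eta,\eta'\in V$ be nonzero. The function $\eta'/\eta$ has degree at most $2g-1$, so it is a quotient of two elements of $H^0(\sO(3gP))$. By \eqref{eq:cond} it is a quotient of two elements of $W_b$, and by linear algebra we may take these in the $\F$-span of $\Lambda_b$. Now \eqref{eq:syz} gives $\theta\eta'/\theta\eta=\sigma(\eta'/\eta)$. Thus $\sigma$ carries the space of functions $V/\eta$ onto $V/\theta\eta$. As $\omega(E+P)$ has no base point, the supremum of the polar divisors of $V/\eta$ is the divisor of zeros of $\eta$ as a section of $\omega(E+P)$. The same holds for $\theta\eta$. So $\sigma$ fixes the class of $\omega(E+P)$, hence that of $L$. By the definition of $\F$ we get $\sigma=1$, which proves the claim.

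For $M\in\tilde G$ we have $M\tau_vM^{-1}=\tau_{Mv}$. By the two claims, $\tilde G$ contains all transvections, and they form a minimal normal subgroup. Any other minimal normal subgroup would centralize this one. It would then act trivially on $V$, and so consist of transvections. This proves (ii).
\end{proof}

Every $M\in\tilde G$ is the restriction to $\tilde V$ of a nonempty product $\kappa^ru$ of the operators defining the $T_u$. The operator
\begin{equation}\label{eq:test}
\kappa y\circ\kappa^ru\circ\kappa y^{-1}=\kappa^{r+2}\,y^{q^{r+1}-1}u^q
\end{equation}
is admissible, as $q\ge h+1$. On $V$ it equals $\kappa y\circ M\circ\kappa y^{-1}$. We call $M$ \emph{degenerate} if this endomorphism of $V$ is not bijective.

\begin{cor}\label{cor:zero}
In the situation of Proposition~\ref{prop:big}:
\begin{itemize}
\item[(i)] each coset of the group of transvections in $\tilde G$ contains a degenerate and a nondegenerate element;
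\item[(ii)] some admissible operator vanishes on $V$.
\end{itemize}
\end{cor}

\begin{proof}
The kernel of $\kappa y\colon\tilde V\to V$ is spanned by a form $z$ of residue $1$. An element $\tau_vM$ is degenerate if and only if $z-v\in MV'$. As $v$ varies, $z-v$ runs through all forms of residue $1$. The hyperplane $MV'\ne V$ contains some of them and not all. This proves (i).

Let $0\ne W\subset V$ be a subspace. The linear form $\Res\circ\kappa y^{-1}$ on $V$ is nonzero. By irreducibility there is $M\in\tilde G$ such that $\kappa y^{-1}(MW)$ contains a form of residue $1$. A transvection $\tau_v$ moves this form to $z$. Hence $\kappa y\circ\tau_v\circ\kappa y^{-1}\circ M$ comes from an admissible operator and lowers the dimension of $W$. Starting from $W=V$ and iterating, we get (ii).
\end{proof}

\section{The proof of Theorem~\ref{thm:main}}\label{sec:proof}

Let $\alpha\colon\Pi_1\to\Pi_2$ be open, with image of index $d$. The prime-to-$p$ abelianization of $\Pi_i$ is free of rank $r=2g+n-1\ge2$, and that of the image is free of rank $d(r-1)+1$. So $d=1$, and $\alpha$ is bijective on prime-to-$p$ abelianizations.

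Let $\tilde U_i\to U_i$ be the pro-cover with group $\Pi_i$. Distinct cusps of $\tilde U_i$ have distinct inertia groups, as one sees in the abelianization of a small open subgroup. So Theorem~\ref{thm:inertia} gives an $\alpha$-equivariant surjection from the cusps of $\tilde U_1$ to those of $\tilde U_2$, which maps stabilizers onto stabilizers. Both sets have $n$ orbits.

Let $H\subset\Pi_2$ be open and normal, and let $X_{1,H}$ and $X_{2,H}$ be the compactified covers defined by $\alpha^{-1}H$ and $H$. We obtain a $\Pi_2/H$-equivariant bijection between their cusps, preserving ramification indices. In particular the two covers have the same type.

\begin{lem}\label{lem:cover}
For a cofinal set of subgroups $H$, both $X_{i,H}$ have enough units, and some element of $\Pi_2/H$ fixes none of their cusps.
\end{lem}

\begin{proof}
Start from any pair of covers as above of genus $g'\ge2$ with at least five cusps. Let $X'$ be one of them, with function field $K'$. For each set $S_0$ consisting of all its cusps but three, choose a function $x$ with divisor supported on $S_0$ which is not a $p$-th power. Let $\ell\ne p$ be a prime exceeding the degrees of all these functions, on both curves. Let $Y\to X'$ be the \'etale cover with group $A=(\Z/\ell)^{2g'}$. The two covers $Y$ correspond under $\alpha$, since $\alpha$ respects inertia. Moreover $A$ acts freely on $Y$.

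Let $M\subset k(Y)$ be generated over $k$ by the functions with divisor supported above $S_0$. It remains to see that $M=k(Y)$. The group $A$ acts on $M$, and it does so faithfully because it acts freely on the cusps. Hence $K'M=k(Y)$. The field $M^A\subset K'$ contains $x$, so $K'/M^A$ is separable of degree less than $\ell$. The ramification indices of $k(Y)/M^A$ are then less than $\ell$, so $M/M^A$ is unramified. As its group is $(\Z/\ell)^{2g'}$, the genus of $M^A$ is at least $g'$. The Hurwitz formula gives $M^A=K'$, and $M=k(Y)$.
\end{proof}

In the next two propositions we replace the curves by such covers $(X_i,S_i)$, with function fields $K_i$, and we replace $\alpha$ by its restriction. We identify $S_1=S_2=S$ and fix distinct $P,Q\in S$.

Theorem~\ref{thm:inertia} attaches an automorphism of $k$ to each cusp. These automorphisms coincide, since the only relation among the inertia groups in the prime-to-$p$ abelianization is the diagonal copy of $\varprojlim\mu_m(k)$. After twisting the $k$-structure of $X_2$, we may assume that they are the identity. Let $\beta$ be the isomorphism of character groups defined by $\beta(\chi)\circ\alpha=\chi$. It preserves exponents, so it induces an isomorphism $J_1'\cong J_2'$. As inflation is injective on $H^1$,
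\begin{equation}\label{eq:ineq}
\gamma(\beta\chi)\le\gamma(\chi).
\end{equation}

\begin{prop}\label{prop:kummer}
If $u_1,u_2$ are units on the two curves with the same divisor, then $\beta\chi(u_1,t)=\chi(u_2,t)$ for all $t$. If a divisor supported on $S$ is principal on one curve, then its product with some power of $p$ is principal on the other.
\end{prop}

\begin{proof}
As $\Z_{(p)}/\Z$ is divisible, it suffices to prove the first assertion for units $x_1,x_2$ with divisor $h'(c-P)$, where $c\ne P$ is a cusp and $h'>0$. Define a homomorphism $\varphi\colon\Z_{(p)}/\Z\to J_2'$ by
\[
\beta\chi(x_1,t)=\chi(x_2,t)\cdot\chi_{\varphi(t)} .
\]
The closure $A$ of its image is an abelian subvariety of $J_2$. Suppose $A\ne0$.

We apply Corollary~\ref{cor:zero}~(ii) to $X_1$, with $\Lambda$ the group of all units equal to $1$ at $Q$, and with $L$ provided by Lemma~\ref{lem:boxall}. We get an admissible $\kappa^ru$ vanishing on $V$. Take $s$ with $q^s>h'$. Composing on the left with $\kappa^s$ and with $\kappa^sx_1$, we see that $\kappa^{r+s}u$ and $\kappa^{r+s}ux_1^{q^r}$ are admissible and vanish on $V$. We replace $x_i$ by $x_i^{q^r}$, which does not change $A$. Put
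\[
q'=q^{r+s},\qquad\chi_0=\chi_L\cdot\chi(u,1/(q'-1)),
\]
and consider the effective divisors $D_0=\dv(u)+(q'-1)P$ and $D_1=D_0+\dv(x_1)$. For a word $\varepsilon$, form $t_\varepsilon$ in base $q'$, and put $D_\varepsilon=\sum q'^iD_{\varepsilon_i}$. Composing our two operators in the order given by $\varepsilon$, and using \eqref{eq:sr}, we get
\begin{equation}\label{eq:vanish}
\gamma\big(\chi_0\cdot\chi(x_1,t_\varepsilon)\big)=0\quad\text{for every word }\varepsilon.
\end{equation}

We pass to $X_2$. The character $\beta\chi_0$ has order dividing $q'-1$ and exponent $D_0/(q'-1)$. So it equals $\chi_{N_0,D_0}$ for some $N_0$ of degree $1$. Therefore
\begin{equation}\label{eq:image}
\beta\big(\chi_0\cdot\chi(x_1,t_\varepsilon)\big)=\chi_{N_0+\varphi(t_\varepsilon),\,D_\varepsilon}.
\end{equation}
For $a\in A$ write $T_\varepsilon(a)=T_{D_\varepsilon}(N_0+a)$. On $X_2$, both $D_0$ and $D_1$ lie in the class $(q'-1)N_0$. So if $\varepsilon'$ has length $l'$, then \eqref{eq:comp} gives, up to a nonzero scalar,
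\[
T_{\varepsilon\varepsilon'}(a)=T_{\varepsilon'}(a)\circ T_\varepsilon(q'^{l'}a).
\]

Choose a word $\varpi$, say of length $l$, such that the generic rank $\rho$ of $T_\varpi$ on $A$ is least possible. By Proposition~\ref{prop:generic}~(i), $\rho\ge1$. Call $\varpi0$ and $\varpi1$ the \emph{blocks}. The map of a block has rank at most $\rho$ at every point of $A$. By minimality, there is a closed $Z\subsetneq A$ outside which the maps of all four words made of two blocks have rank exactly $\rho$.

Put $q''=q'^{l+1}$. If $\varepsilon$ is a concatenation of blocks, then $t_\varepsilon=t_{\varpi0}+q'^lt''$, where $t''$ is formed in base $q''$ from the last digits of the blocks. Also $q''t_{\varpi0}=t_{\varpi0}$. We apply Proposition~\ref{prop:digits} in base $q''$ to the homomorphism $t\mapsto\varphi(q'^lt)$ and the closed set $Z-\varphi(t_{\varpi0})$. It yields a concatenation of blocks $\varepsilon$ such that $a=\varphi(t_\varepsilon)$ satisfies $q''^ja\notin Z$ for all $j$.

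Every power of $T_\varepsilon(a)$ is now a composite of maps of rank at most $\rho$, in which any two consecutive maps compose to a map of rank $\rho$. So each map is injective on the image of the preceding one, and the stable rank of $T_\varepsilon(a)$ is $\rho$. By Lemma~\ref{lem:hw}, the character \eqref{eq:image} has $\gamma=\rho>0$. This contradicts \eqref{eq:ineq} and \eqref{eq:vanish}, and proves the first assertion.

Let $u_1$ be a unit on $X_1$. There is a unit $u_2$ with divisor $p^em\dv(u_1)$, for some $e$ and some $m$ prime to $p$. Then $\chi(u_2,1/m)=\beta\chi(u_1^{p^em},1/m)=1$, so $u_2$ is an $m$-th power. The same argument works with the curves exchanged.
\end{proof}

\begin{prop}\label{prop:iso}
There is an isomorphism of schemes $X_1\to X_2$ inducing the identity on $S$.
\end{prop}

\begin{proof}
Let $\Lambda^{(i)}$ be the group of units on $X_i$ equal to $1$ at $Q$, viewed as a lattice of divisors. By Proposition~\ref{prop:kummer}, $\Lambda^{(0)}=\Lambda^{(1)}\cap\Lambda^{(2)}$ has index a power of $p$ in both. Let $e_i$ be maximal with $\Lambda^{(0)}\subset p^{e_i}\Lambda^{(i)}$. On $X_i$ we take $\Lambda=p^{-e_i}\Lambda^{(0)}$. The extension $K_i/k(\Lambda)$ is purely inseparable, and $\Lambda$ contains an element which is not a $p$-th power in $K_i$. So $k(\Lambda)=K_i$.

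We say that units $u_1,u_2$ \emph{match} if $p^{e_1}\dv(u_1)=p^{e_2}\dv(u_2)$. This identifies the two groups $\Lambda$ and the two monoids $\Lambda_\infty$. We choose the units $y$ so that they match. Let $\beta'$ be $\beta$ followed by the $p^{e_1-e_2}$-th power map. It still satisfies \eqref{eq:ineq}, and $\beta'\chi(u_1,t)=\chi(u_2,t)$ for matching units.

\begin{claim}
A formal sum $r=\sum a_vv$, with $a_v\in\F_p$ and $v\in\Lambda_\infty$, vanishes in $K_1$ if and only if it vanishes in $K_2$.
\end{claim}

We apply Proposition~\ref{prop:big} on both curves. We choose the two values of $b_0$, and the two values of $m$, in the ratio that makes the sets $\Lambda_{b_0}$, $\Lambda_m$ and $\Lambda_{m-b_0}$ match, and so that $r$ is supported on $\Lambda_{b_0}$. Lemma~\ref{lem:boxall}, applied to $J_1[\ell^\infty]$ and $J_2[\ell^\infty]$ for a prime $\ell\neq p$, gives $L_1$ such that the orbits of both $L_1$ and $L_2=\beta'L_1$ avoid the respective sets $Z$. Take a large $q$ adapted to both. We obtain groups $\tilde G_i$ acting on spaces $V_i$.

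Let $\mathcal G\subset\tilde G_1\times\tilde G_2$ be generated by the pairs $(T_u,T_u)$, $u\in\Lambda_m$. It surjects onto both factors. An element $(M_1,M_2)\in\mathcal G$ is given by the same product of generators on both sides, so the units in the two operators \eqref{eq:test} match. By \eqref{eq:sr} and \eqref{eq:ineq},
\begin{equation}\label{eq:mono}
M_1\text{ is degenerate}\quad\Longrightarrow\quad M_2\text{ is degenerate}.
\end{equation}

Suppose that one of the projections of $\mathcal G$ has a nontrivial kernel. This kernel is a normal subgroup of the other factor, so it contains all transvections of that factor. We use Corollary~\ref{cor:zero}~(i). If that factor is $\tilde G_2$, choose a pair with $M_1$ degenerate, and change $M_2$ by a transvection to make it nondegenerate. If it is $\tilde G_1$, choose a pair with $M_2$ nondegenerate, and change $M_1$ to make it degenerate. Either way we contradict \eqref{eq:mono}.

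So $\mathcal G$ is the graph of an isomorphism $\tilde G_1\to\tilde G_2$ sending $T_u$ to $T_u$. Restricted to the minimal normal subgroups, it is an isomorphism of additive groups $V_1\to V_2$ which commutes with all $T_u$. Hence, for $u\in\Lambda_{m-b_0}$, the operator $\kappa\circ ru=\sum a_vT_{uv}$ vanishes on $V_1$ if and only if it vanishes on $V_2$. The claim follows from Proposition~\ref{prop:big}~(iii).

By the claim, the subfields $\F_p(\Lambda)$ of $K_1$ and $K_2$ are isomorphic by a map which respects matching on $\Lambda$. Extend the induced isomorphism of their fields of constants to $k$. This gives $K_2\cong K_1$, and so an isomorphism of schemes $\iota\colon X_1\to X_2$. For each cusp $c\ne P,Q$, some element of $\Lambda$ has as divisor a positive multiple of $c-P$. Thus $\iota$ is the identity on $S\setminus\{Q\}$. It fixes $Q$ by Lemmas~\ref{lem:rigid}~(ii) and~\ref{lem:cover}.
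\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We return to the original curves. For $H$ as in Lemma~\ref{lem:cover}, let $I_H$ be the set of isomorphisms of schemes $X_{1,H}\to X_{2,H}$ inducing the given bijection of cusps. It is nonempty by Proposition~\ref{prop:iso}. By Lemma~\ref{lem:rigid} its elements are $\Pi_2/H$-equivariant, so the $I_H$ form a projective system. By the same lemma, an element of $I_H$ is determined by the automorphism it induces on $k$. The automorphisms which occur form a coset of an open subgroup of $\operatorname{Gal}(k/\F_p)$, since the curves and their cusps are defined over a finite field. By compactness $\varprojlim I_H$ is nonempty.

We thus have an $\alpha$-equivariant isomorphism $\tilde U_1/\ker\alpha\to\tilde U_2$, lying over an isomorphism $U_1\to U_2$. The cover $\tilde U_2\to U_2$ is the maximal tame, respectively tame prosolvable, one. So the same is true of $\tilde U_1/\ker\alpha\to U_1$. Hence $\ker\alpha=1$, and $\alpha$ is induced by $U_1\to U_2$.

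For uniqueness, consider an automorphism of the scheme $\tilde U_1$ which commutes with $\Pi_1$. It fixes every cusp, since cusps are determined by their inertia groups. It acts trivially on an inertia group $\varprojlim\mu_m(k)$, hence on $k$. By Lemma~\ref{lem:rigid}~(i) it is the identity.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:hom}]
Suppose that there is an open homomorphism, and let $x$ be a closed point in the closure of $x_2$. Composing with specialization gives an open homomorphism $\pi_1^t(x_1)\to\pi_1^t(x)$. By Theorem~\ref{thm:main}, $x=x_1$. Closed points are dense in the closure of $x_2$, so $x_2=x_1$. The converse is clear.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:finite}]
Take the prosolvable groups $\Pi_i$. If there is no such finite group, then for each open normal $H\subset\Pi_2$ the set of surjections $\Pi_1\to\Pi_2/H$ is nonempty. It is finite, as $\Pi_1$ is finitely generated. An element of the projective limit is a surjection $\Pi_1\to\Pi_2$, contrary to Theorem~\ref{thm:main}.
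\end{proof}

\section{Remarks}\label{sec:rmk}

\subsection{Isomorphisms}
The tame fundamental group of a hyperbolic curve determines its type \cite{Tam03}, and the \'etale fundamental group determines the tame one \cite[Corollary~1.10]{Tam99}. So Theorem~\ref{thm:main} contains Tamagawa's conjecture for affine hyperbolic curves over $\overline{\F}_p$: either group determines the curve as a scheme.

\subsection{The remaining cases of the conjecture}
Our operators are built from units, so the argument says nothing about projective curves. It also needs the source curve to be defined over $\overline{\F}_p$, in two ways. Differences of cusps must be torsion for the units to exist. And $\tilde G$ must be finite, so that inverses of the $T_u$, and with them the transvections, are again products of Cartier operators and hence come from characters.

\end{document}
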